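\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\title{Infinite $q$-Wedges and Gapped Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\em Proof.}\hspace{2mm}}
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bw}{\mathbf w}

\begin{document}
\maketitle
\begin{abstract}
Stern realized the level 1 modules of $U_q(\widehat{\mathfrak{sl}}_n)$ by
$q$-wedges in a formal infinite tensor product, subject to a convergence
conjecture. The conjecture is proved, and the realization is made analytic.
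For every $n\ge2$ and $0<q<1$, with all spectral parameters equal to $1$, the
wedges converge and identify the Hilbert completions of these modules with
irreducible representations of the half-infinite spin chain. Wedges infinite
in both directions give $n$ pure ground states, whose spectral gap is found
exactly. For $n=2$, that is, for the XXZ antiferromagnet at every
$\Delta>1$, the space of states over these ground states is shown to be the
Fock space of spin $1/2$ particles conjectured by Davies, Foda, Jimbo, Miwa
and Nakayashiki.
\end{abstract}

\section{Representations of $U_q(\widehat{\mathfrak{sl}}_n)$}
\subsection{Evaluation modules}
Fix $n\ge2$ and $q=e^{-\lambda}$ with $\lambda>0$. Put $p=q^{2n}$ and
$(y)_\infty=\prod_{m\ge0}(1-yp^m)$. Congruences are modulo $n$, and
$[m\equiv j]$ is $1$ or $0$ according as the congruence holds or not. The
conventions are those of \cite{S}. The main results are
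Theorems~\ref{realize}, \ref{gap} and~\ref{fock}.

Let $U$ be the quantum affine algebra generated by $E_j,F_j,K_j^{\pm1}$,
$j\in\mathbb Z/n$, with coproduct
\[
K_j\mapsto K_j\otimes K_j,\qquad
E_j\mapsto E_j\otimes K_j+1\otimes E_j,\qquad
F_j\mapsto F_j\otimes1+K_j^{-1}\otimes F_j .
\]
Write $U^-$ for the subalgebra generated by the $F_j$, and $U^{\ge0}$ for the
one generated by the $E_j$ and $K_j^{\pm1}$. Set
$\kappa_j(m)=[m\equiv j]-[m\equiv j+1]$. The modules $V(z)$ and $V^\vee(z)$
have orthonormal bases $u_m$ and $\bar u_m$, $m\in\mathbb Z$, with
\begin{align*}
E_ju_{m+1}&=[m\equiv j]u_m,& F_ju_m&=[m\equiv j]u_{m+1},&
K_ju_m&=q^{\kappa_j(m)}u_m,\\
E_j\bar u_m&=-[m\equiv j]\bar u_{m+1},&
F_j\bar u_{m+1}&=-[m\equiv j]\bar u_m,&
K_j\bar u_m&=q^{-\kappa_j(m)}\bar u_m .
\end{align*}
Reading the indices modulo $n$ gives $n$-dimensional modules $V$ and
$V^\vee$, with bases $v_a$ and $\bar v_a$, $1\le a\le n$. The identification
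$u_{a-nd}=z^dv_a$ exhibits $V$ as the value of $V(z)$ at $z=1$.

The conjugate-linear anti-involution $E_j^\dagger=qK_jF_j$,
$K_j^\dagger=K_j$ respects the coproduct. A sesquilinear form $\beta$ between
two modules is {\em contravariant} if $\beta(Xx',x)=\beta(x',X^\dagger x)$.
The inner products above are contravariant. So is the usual positive definite
form on the irreducible module $L_i$ of highest weight $\Lambda_i$. Let
$|i\rangle$ be its unit highest weight vector and $\cH_i$ its Hilbert
completion. Let $D$ be the principal degree, so that $D|i\rangle=0$ and each
$F_j$ raises $D$ by one. The number $Z=\tr_{\cH_i}q^{2D}$ is finite and
independent of $i$.

\medskip\noindent{\bf Lemma}\hspace{1mm}
{\em Let each of $M,M'$ have the form $W\otimes L_i$ or $L_i\otimes W$, where
$W$ is trivial or is one of the four modules above. Define $M_0,M'_0$ by
replacing $L_i$ with $\mathbb C|i\rangle$. Each value of a contravariant form
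on $M'\times M$ is a finite linear combination of its values on
$M_0'\times M_0$, with coefficients independent of the form. A contravariant
form on $L_i$, $V\otimes L_i$ or $V^\vee\otimes L_i$ is a multiple of the
inner product.}

\medskip\pf
The subspace $M_0$ is stable under $U^{\ge0}$, and $M=U^-M_0$; likewise for
$M'$. In $\beta(Yx',Xx)=\beta(x',Y^\dagger Xx)$, write $Y^\dagger X$ as an
element of $U^-U^{\ge0}$ and move the first factors back to the left. This
proves the first claim. For $W=V$ or $V^\vee$, the $n$ basis vectors of $M_0$
have distinct weights. They are linked to one another by the $F_j$,
$j\not\equiv i$, and their adjoints. Hence the form is scalar on $M_0$.
\done

\subsection{$q$-antisymmetrization}
Let $e$ be the orthogonal projection of $V\otimes V$ onto the span of the
vectors $v_b\otimes v_a-qv_a\otimes v_b$, $a<b$. For
$P\in V(z_1)\otimes V(z_2)$ put $P^\sigma(z_1,z_2)=P(z_2,z_1)$. The Hecke
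operator of \cite{S} can be written as
\[
PT=\frac{(q^2-1)z_1P-\big((q^2z_1-z_2)(1-e)+(q^2z_2-z_1)e\big)P^\sigma}
{z_1-z_2}.
\]
It commutes with $U$ and with symmetric Laurent polynomials, and
$(T+1)(T-q^2)=0$. In the basis $u_m$, one has
$(u_m\otimes u_m)T=-u_m\otimes u_m$ and, for $l>m$,
\begin{equation}\label{hecke}
(u_l\otimes u_m)T=-q^{1+[l\equiv m]}u_m\otimes u_l
+(1-q^2)\sum_{0<tn<l-m}u_{l-tn}\otimes u_{m+tn}.
\end{equation}
With the quadratic relation, this shows that $T$ preserves the span of the
tensors whose indices lie in any given interval.

The wedge $u_{m_1}\wedge\cdots\wedge u_{m_N}$ is
$(u_{m_1}\otimes\cdots\otimes u_{m_N})\sum_{\sigma\in S_N}T_\sigma$. By the
straightening rules of \cite[\S1.3]{KMS}, any wedge is a combination of wedges
with strictly decreasing indices in the same interval. In particular
$\cW=\ker(T-q^2)$ is spanned by the $u_l\wedge u_m$, $l>m$. By (\ref{hecke}),
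in a nonzero element of $\cW$ the largest index occurs in the first factor
and the smallest occurs in the second. Also,
\begin{equation}\label{W}
P\in\cW\iff P=\check R(z_1/z_2)P^\sigma,\qquad
\check R(y)=e+\frac{1-q^2y}{y-q^2}(1-e).
\end{equation}

A tensor $u_{\bf m}=u_{m_1}\otimes u_{m_2}\otimes\cdots$ is semi-infinite if,
for some $i$, $m_r=i-r+1$ for all large $r$. It was conjectured in \cite{S}
that each coefficient of $\sum_{\sigma\in S_\infty}u_{\bf m}T_\sigma$
converges as a power series in $q$. The sums are in fact finite.

\begin{prop}
Suppose that $m_r=k_r=i-r+1$ for $r>N$ and $m_r>i-N$ for $r\le N$. Then
$u_{\bf k}$ does not occur in $u_{\bf m}T_\sigma$ unless $\sigma\in S_N$.
Hence every coefficient of a semi-infinite wedge is a polynomial in $q$.
\end{prop}
\pf
Let $\sigma\in S_M\setminus S_{M-1}$ with $M>N$. Then
$T_\sigma=T_{\sigma'}T_{M-1}T_{M-2}\cdots T_r$ with $\sigma'\in S_{M-1}$ and
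$r<M$. In every term of $u_{\bf m}T_{\sigma'}$, the first $M-1$ indices exceed
$m_M$. By (\ref{hecke}), $T_{M-1}$ makes the $M$-th index greater than
$m_M=k_M$, and the remaining operators do not change it. Any two tensors with
the same tail satisfy the hypothesis for large $N$.
\done

\subsection{Vertex operators}
There is a unique intertwiner $L_i\to V(z)\widehat\otimes L_{i-1}$,
$x\mapsto\sum_ku_{i-k}\otimes\Phi_kx$, such that $\Phi_k$ raises degree by $k$
and
\[
\Phi_0|i\rangle=g^{-1/2}|i-1\rangle,\qquad g=(q^{2n})_\infty/(q^2)_\infty;
\]
see \cite{DJO}. On $L_i$, it satisfies
$\Phi_kK_j=q^{\kappa_j(i-k)}K_j\Phi_k$ and
\begin{equation}\label{int}
\begin{aligned}
\Phi_kE_j&=E_j\Phi_k+[j\equiv i-k]K_j\Phi_{k-1},\\
\Phi_kF_j&=q^{-\kappa_j(i-k)}F_j\Phi_k+[j\equiv i-k-1]\Phi_{k+1}.
\end{aligned}
\end{equation}
The two-point functions are known \cite{DO}; see also \cite{DFJMN} for $n=2$
and the free field formulas of \cite[Theorem 3.3]{K}. In the present
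normalization they read
\begin{align}
\sum_k\langle i-2|\Phi_{-k}\Phi_k|i\rangle\,t^k&=g^{-1}(1-qt)\psi(t^n),
\qquad\psi(y)=\frac{(q^{2n+2}y)_\infty}{(q^{2n}y)_\infty},\label{F1}\\
\sum_k\|\Phi_k|i\rangle\|^2\,t^k&=g^{-1}\,\frac{1-q^{2n}t^n}{1-q^2t}\,
\frac{(q^{4n}t^n)_\infty}{(q^{2n+2}t^n)_\infty}.\label{F2}
\end{align}
The second is the two-point function of $\Phi$ with the dual vertex operator,
which by uniqueness is its adjoint. Put $\nu(k)=k+\lfloor k/n\rfloor$. The
$q$-binomial theorem turns (\ref{F2}) into
\begin{equation}\label{asym}
\lim_{k\to\infty}q^{-2\nu(k)}\|\Phi_k|i\rangle\|^2
=C:=g^{-1}(q^{2n-2})_\infty/(q^{2n})_\infty>0 .
\end{equation}

By (\ref{int}), the rule
\begin{equation}\label{dual}
\bar u_{i-k}\otimes x\longmapsto q^{-k}\Phi_kx
\end{equation}
defines a homomorphism $V^\vee(z)\otimes L_i\to L_{i-1}$. Precompose it with
the shifts of the index by multiples of $n$, and pull back the inner product.
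The Lemma and (\ref{asym}) then give
\begin{equation}\label{decay}
\|\Phi_kx\|=O(q^{\nu(k)})\qquad(x\in L_i).
\end{equation}
So $\Phi^a(\zeta)x=\sum_{k\equiv i-a}\zeta^k\Phi_kx$ converges in $\cH_{i-1}$
for $0<|\zeta|<q^{-1-1/n}$. Set
\[
\Phi(\zeta)=\sum_av_a\otimes\Phi^a(\zeta),\qquad
\Theta^a(\zeta)=\Phi^a(q^{-1}\zeta).
\]
An omitted argument is understood to be $1$.

\begin{prop}\label{unitary}
For $|\zeta|=1$ the operators $\Phi^a(\zeta)$ and $\Theta^a(\zeta)$ are
bounded, and at equal arguments
\[
\sum_a\Phi^{a\dagger}\Phi^a=1,\qquad\Phi^a\Phi^{b\dagger}=\delta_{ab},\qquad
\Theta^{a\dagger}\Theta^b=\delta_{ab},\qquad\sum_a\Theta^a\Theta^{a\dagger}=1.
\]
In particular $\Phi(\zeta):\cH_i\to V\otimes\cH_{i-1}$ is unitary.
\end{prop}
\pf
Conjugation by $\zeta^D$ reduces this to $\zeta=1$. Consider
$\Phi:L_i\to V\otimes\cH_{i-1}$ and the map
$\Theta:V^\vee\otimes L_i\to\cH_{i-1}$, $\bar v_a\otimes x\mapsto\Theta^ax$.
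The image of a vector is a square-summable series of homogeneous terms,
involving finitely many eigenvalues of the $K_j$. By (\ref{int}), applying a
generator term by term gives another such series. Adjointness of $X$ and
$X^\dagger$ can therefore be checked term by term, so both maps pull the inner
product back to a contravariant form.

By the Lemma these forms are scalar. Both scalars are $1$, since (\ref{F2})
gives
\[
\sum_k\|\Phi_k|i\rangle\|^2=1,\qquad
\sum_{k\equiv0}q^{-2k}\|\Phi_k|i\rangle\|^2=1 .
\]
Thus $\Phi$ and $\Theta$ are isometries. Their adjoints are bounded and
satisfy the adjoints of (\ref{int}), so the same argument shows that
$\Phi\Phi^\dagger$ and $\Theta\Theta^\dagger$ are scalar. Being nonzero
projections, they equal $1$.
\done

Let $\Phi(\zeta_1,\ldots,\zeta_N):\cH_i\to V^{\otimes N}\otimes\cH_{i-N}$ be
the composition in which $\Phi(\zeta_1)$ acts first and produces the first
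factor. Write $\Phi^{(N)}=\Phi(1,\ldots,1)$. Define $Gv_a=av_a$, let $G_r$ be
$G$ acting in the $r$-th factor, and put
\[
R(\eta)=\eta\,\frac{\psi(\eta^n)}{\psi(\eta^{-n})}\,
\eta^{-G_1}\check R(\eta^n)\,\eta^{G_2}.
\]
This is unitary for $|\eta|=1$, and $R(1)=1$.

\begin{prop}\label{exchange}
{\rm(a)} For $|\zeta_1|=|\zeta_2|=1$,
$\Phi(\zeta_1,\zeta_2)=R(\zeta_1/\zeta_2)\Phi(\zeta_2,\zeta_1)$.

\noindent{\rm(b)} Up to a nonzero scalar,
$\langle i-N|\Phi^{(N)}|i\rangle$ is the value of
$u_i\wedge u_{i-1}\wedge\cdots\wedge u_{i-N+1}$ at $z_1=\cdots=z_N=1$.
\end{prop}
\pf
Let $P_N$ be the formal composition
$L_i\to V(z_1)\otimes\cdots\otimes V(z_N)\widehat\otimes L_{i-N}$, divided by
$\prod_{r<s}\psi(z_r/z_s)$. By (\ref{F1}),
$\langle i-2|P_2|i\rangle=g^{-1}u_i\wedge u_{i-1}$. By induction on degrees,
the intertwining relations put every matrix element of $P_2$ in the submodule
generated by this one, hence in $\cW$. The substitution $z=\zeta^n$ turns
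$\sum_ku_{i-k}\otimes\Phi_k$ into $\zeta^{G-i}\Phi(\zeta)$. The formal series
become the Fourier series of the matrix elements of the bounded operators,
which are continuous on the torus. Now (\ref{W}) gives (a).

Put $P=\langle i-N|P_N|i\rangle$. Fix the indices in all places except $r$ and
$r+1$. Degrees are bounded below, so working inward from both ends shows that
only finitely many terms contribute. The result is a combination of matrix
elements of $P_2$ with symmetric Laurent polynomials as coefficients, so it
lies in $\cW$. The first index in $P$ is at most $i$, and the last is at least
$i-N+1$. By the property of $\cW$ noted before (\ref{W}), these bounds pass to
all places. So $P$ is a finite sum with $PT_r=q^2P$ for all $r$, and is
therefore a multiple of $P\sum_\sigma T_\sigma$. There is only one strictly
decreasing sequence of $N$ indices in $[i-N+1,i]$. Since $P\ne0$ and
$\psi(1)\neq0$, this proves (b).
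\done

\noindent{\bf Remark}\hspace{1mm}
As identities between matrix elements, Propositions~\ref{unitary}
and~\ref{exchange}(a) are the invertibility and commutation relations of
\cite{DFJMN,JM,K}. Their operator form is what is needed below. Part (b) goes
back to \cite{S}, and its scalar is accounted for by the factorization theorem
of \cite{KMS}. In that paper infinite antisymmetrization is avoided by passing
to a quotient.

\section{The space of states}
\subsection{Transfer matrices}
Following \cite{DFJMN,JM}, let $\cF$ be the space of Hilbert--Schmidt
operators on $\cH=\bigoplus_{i\in\mathbb Z/n}\cH_i$. Let $\cF_{ij}$ consist of
the maps $\cH_j\to\cH_i$. Let $\cF^0$ be the span of the operators
$|x\rangle\langle x'|$ with $x,x'\in\bigoplus L_i$. For $f\in\cF^0$ define
\begin{equation}\label{T}
\cT(\zeta)f=\sum_a\Phi^a(\zeta)\,f\,\Phi^a(q^{-1}/\bar\zeta)^\dagger
=\sum_r\zeta^r\cT_rf,\qquad q^{1/n}<|\zeta|<q^{-1-1/n}.
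\end{equation}
The series converges by (\ref{decay}). On $\cF_{ij}$, $\cT_r$ vanishes unless
$r\equiv i-j$, and in that case
\begin{equation}\label{Tr}
\cT_rf=\sum_lq^{-l}\,\Phi_{r+l}\,f\,\Phi_l^\dagger .
\end{equation}
Clearly
\begin{equation}\label{reflect}
(\cT(\zeta)f)^\dagger=\cT(q^{-1}/\bar\zeta)f^\dagger .
\end{equation}

For $|\zeta|=1$, $\cT(\zeta)f=\sum_a\Phi^a(\zeta)f\Theta^a(\zeta)^\dagger$,
which is unitary on $\cF$ by Proposition~\ref{unitary}. By (\ref{reflect}),
$\cT(\zeta)$ is also unitary for $|\zeta|=q^{-1}$. The matrix elements of a
product of $\Theta$'s are those of the corresponding product of $\Phi$'s
conjugated by $q^{-D}$, so Proposition~\ref{exchange}(a) holds for $\Theta$
with the same unitary $R$. The two copies of $R$ cancel in
$\cT(\zeta_2)\cT(\zeta_1)$. Hence the $\cT(\zeta)$, $|\zeta|=1$, commute, and
their Fourier coefficients $\cT_r$ are commuting normal contractions. A point
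$(t_r)$ of their joint spectrum will be viewed as a Laurent series
$\tau(\zeta)=\sum t_r\zeta^r$.

Put $z=\zeta^n$, $\theta(y)=(y)_\infty(p/y)_\infty$ and
\[
b_{s,\vartheta}(\zeta)=q^{-s}\zeta^s\,
\frac{\theta(q^se^{-\ii\vartheta}z)}{\theta(q^{-s}e^{-\ii\vartheta}z)},
\qquad 0<s<n .
\]
In the annulus $1\le|z|\le q^{-n}$ this function has the single zero
$z=q^{-s}e^{\ii\vartheta}$. It has modulus one on both boundary circles,
because $\theta(py)=\theta(1/y)=-y^{-1}\theta(y)$. Let $\cB_M$ be the set of
products
\[
\tau=c\prod_{l=1}^Mb_{s_l,\vartheta_l},\qquad|c|=1,\qquad1\le s_l\le n-1,
\qquad\sum_l s_l\in\mathbb Z,
\]
and let $\cB=\bigcup_{M\ge0}\cB_M$. The pairs $(s_l,\vartheta_l)$ will be
called the zeros of $\tau$.

\begin{prop}\label{blaschke}
The joint spectral measure of the $\cT_r$ is carried by $\cB$. On $\cF_{ij}$,
$\sum s_l\equiv i-j$.
\end{prop}
\pf
Let $f\in\cF^0$ be an eigenvector of $f\mapsto[D,f]$, with spectral measure
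$\mu_f$. The vectors $\cT_rf$ belong to distinct eigenvalues, so they are
orthogonal. By (\ref{T}),
\[
\int\sum_r|t_r|^2\varrho^{2r}\,d\mu_f<\infty\qquad
(q^{1/n}<\varrho<q^{-1-1/n}).
\]
A countable family of such $f$ spans a dense subspace. So almost every $\tau$
is holomorphic in the annulus (\ref{T}), and $\cT(\zeta)$ acts on $\cF^0$ as
multiplication by $\tau(\zeta)$. Unitarity at a countable dense set of points
shows that almost every $\tau$ has modulus one on $|\zeta|=1$ and on
$|\zeta|=q^{-1}$.

By reflection, $\tau(\zeta)\overline{\tau(1/\bar\zeta)}=1$ for
$q^{1/n}<|\zeta|<q^{-1/n}$. Thus $\tau$ has no zeros with $1\le|z|<q^{-1}$.
Reflection in the other circle excludes $q^{1-n}<|z|\le q^{-n}$. On
$\cF_{ij}$, $\tau$ is $\zeta^{i-j}$ times a function of $z$. Divide it by the
factors $b_{s,\vartheta}$ belonging to its finitely many zeros. The logarithm
of the modulus of the quotient is harmonic and vanishes on the boundary, so
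the quotient is constant. Comparing monodromies gives the congruence.
\done

In the topology of coefficientwise convergence each $\cB_M$ is compact. By
Hurwitz's theorem it is also open in the closure of $\cB$. So a compactly
supported continuous function on $\cB$ defines an element of the $C^*$-algebra
generated by the $\cT_r$. Let $\Sigma$ be the intersection of $\cB$ with the
spectrum of this algebra; it is the support of the spectral measure in $\cB$.

Conjugation by the operator acting on $\cF_{ij}$ as $e^{2\pi\ii i/n}$
multiplies $\cT(\zeta)$ by a constant. Hence functions of the zeros preserve
each $\cF_{ij}$. The unitary $\cT=\cT(1)$ commutes with them and maps
$\cF_{ij}$ onto $\cF_{i-1,j-1}$.

\begin{prop}\label{vacuum}
The spectral subspace of $\cB_0$ is spanned by the $n$ vectors
$\Omega_i=Z^{-1/2}q^D|_{\cH_i}$, and $\cT(\zeta)\Omega_i=\Omega_{i-1}$.
\end{prop}
\pf
The last claim follows from $\Phi^a(\zeta)q^D=q^D\Theta^a(\zeta)$ and
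Proposition~\ref{unitary}.

The vectors $\Phi_{k_1}^\dagger\cdots\Phi_{k_N}^\dagger|i-N\rangle$, $N\ge0$,
span $L_i$. Indeed, $\Phi_{-1}F_i|i\rangle=\Phi_0|i\rangle\neq0$, so
$\Phi_{-1}^\dagger|i-1\rangle$ spans the part of degree one. The adjoint of
the first relation (\ref{int}) then shows, by induction on $N$, that the span
is stable under all the $E_j^\dagger$.

The subspace in question is the common kernel of the $\cT_r$, $r\ne0$. It is
stable under conjugation by $\zeta^D$, $|\zeta|=1$, and under
$f\mapsto f^\dagger$. It therefore suffices to consider an element
$f\in\cF_{ii}$ that raises degree by some $d\ge0$. By
Proposition~\ref{unitary},
$\Phi^a(\zeta)f=(\cT f)\Theta^a(\zeta)$ for $|\zeta|=1$. Put
$X_N=(\cT^Nf)q^{-D}$, an operator of degree $d$ on $L_{i-N}$. Taking Fourier
coefficients gives $\Phi_kX_N=X_{N+1}\Phi_k$, whence
\[
X_0^\dagger\,\Phi_{k_1}^\dagger\cdots\Phi_{k_N}^\dagger|i-N\rangle
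=\Phi_{k_1}^\dagger\cdots\Phi_{k_N}^\dagger X_N^\dagger|i-N\rangle .
\]
If $d>0$ the right side vanishes, so $f=0$. If $d=0$, then
$X_N^\dagger|i-N\rangle=c_N|i-N\rangle$, and the choice $k_1=\cdots=k_N=0$
shows that $c_N=c_0$. So $X_0$ is scalar.
\done

\subsection{The thermodynamic limit}
Let $\cA$ be the $C^*$-algebra of the chain with a copy of $V$ at each
integer. Let $\cA_+$ be the subalgebra of the positive sites, and $S$ the
shift to the right. For $B$ supported in $[1,N]$, set
\[
\pi(B)=\Phi^{(N)\dagger}(B\otimes1)\Phi^{(N)} .
\]
By Proposition~\ref{unitary} this is a representation of $\cA_+$ on each
$\cH_i$. It acts on $\cF$ by left multiplication, and there
$\cT\pi(SB)\cT^{-1}=\pi(B)$. This last formula extends $\pi$ to a
representation of $\cA$ on each $\cF_{ij}$. Put
$\omega_i(B)=\langle\Omega_i,\pi(B)\Omega_i\rangle$, so that
$\omega_i\circ S=\omega_{i-1}$.

Let $\Psi_{i,N}\in V^{\otimes N}$ be the value of
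$u_i\wedge\cdots\wedge u_{i-N+1}$ at $z_1=\cdots=z_N=1$, scaled to unit
length. The proof below shows that this value is nonzero for large $N$.

\begin{thm}\label{realize}
Let $n\ge2$ and $0<q<1$.

\noindent{\rm(a)} The representations of $\cA_+$ on $\cH_0,\ldots,\cH_{n-1}$
are irreducible and pairwise inequivalent.

\noindent{\rm(b)} For $X,Y\in U^-$ and local $B\in\cA_+$,
\[
\lim_{N\to\infty}\langle X\Psi_{i,N},\,B\,Y\Psi_{i,N}\rangle
=\langle i|X^\dagger\pi(B)Y|i\rangle .
\]

\noindent{\rm(c)} Place $\Psi_{i+M,M+N}$ on the sites $1-M,\ldots,N$. As
$M,N\to\infty$, its expectation values converge to $\omega_i$. The restriction
of $\omega_i$ to $\cA_+$ has the density matrix $q^{2D}/Z$ on $\cH_i$.
\end{thm}
\pf
Let $\cE(\sigma)=\sum_a\Phi^a\sigma\Phi^{a\dagger}$, a contraction on the
trace class. For $f\in\cF^0$, and by continuity for all $f\in\cF$,
\[
\cE(q^{D/2}fq^{D/2})=q^{D/2}\big(\cT(q^{-1/2})f\big)q^{D/2}.
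\]
Here $f\mapsto q^{D/2}fq^{D/2}$ is bounded from $\cF$ to the trace class, with
dense range. By the maximum principle, $|\tau(q^{-1/2})|<1$ whenever $\tau$
has a zero. So the powers of $\cT(q^{-1/2})$ tend strongly to zero on the
orthogonal complement of the $\Omega_i$. It follows that, for every trace
class $\sigma$ with diagonal blocks $\sigma_{ii}$,
\begin{equation}\label{mix}
\Big\|\cE^N(\sigma)-\sum_i\tr(\sigma_{ii})\,\Omega_{i-N}^2\Big\|_1
\longrightarrow0 .
\end{equation}

(a) Suppose $X$ commutes with $\pi(\cA_+)$ on $\cH$. For each $N$,
$X=\Phi^{(N)\dagger}(1\otimes X_N)\Phi^{(N)}$ with $\|X_N\|=\|X\|$. If all
$\tr\sigma_{ii}$ vanish, then $\tr(\sigma X)=\tr(\cE^N(\sigma)X_N)\to0$. So
$X$ is a combination of the projections onto the $\cH_i$.

(b) Put $\iota_Nx=\langle i-N|\Phi^{(N)}x\in V^{\otimes N}$. Since
$\langle i-N|F_j=0$, the map $\iota_N$ commutes with $U^-$. For $B$ supported
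in $[1,m]$, let $\cE_B(\sigma)$ be the partial trace over $V^{\otimes m}$ of
$(B\otimes1)\Phi^{(m)}\sigma\Phi^{(m)\dagger}$. Its trace is
$\tr(\sigma\pi(B))$. By (\ref{mix}),
\[
\langle\iota_Nx',B\iota_Nx\rangle
=\langle i-N|\,\cE^{N-m}\cE_B\big(|x\rangle\langle x'|\big)\,|i-N\rangle
\longrightarrow Z^{-1}\langle x',\pi(B)x\rangle .
\]
In particular $\|\iota_N|i\rangle\|^2\to Z^{-1}$. Now apply
Proposition~\ref{exchange}(b).

(c) After a shift, $B$ is supported in $[1,m]$. Before normalization, its
expectation is
\[
\langle i-N|\,\cE^{N-m}\cE_B\cE^M\big(|i+M\rangle\langle i+M|\big)\,
|i-N\rangle .
\]
Two applications of (\ref{mix}) give the limit
$Z^{-1}\tr(\Omega_i^2\pi(B))$. Divide by the same expression for $B=1$.
\done

\noindent{\bf Remarks}

\smallskip\noindent
1. An embedding of $L_i$ into a half-infinite tensor product was conjectured
in \cite{DFJMN}. For $n=2$, Etingof \cite{E} proved that its coefficients
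converge $q$-adically. Theorem~\ref{realize} holds for all $n$ and for
numerical $q$. It also shows that $L_i$ is dense in an irreducible space of
states of the half chain. Part (c) supplies the doubly infinite wedge proposed
in the last remark of \cite{S}.

\smallskip\noindent
2. The density matrix $q^{2D}/Z$ is the one predicted by Baxter's corner
transfer matrix method \cite{B}. The use of $\cE$ is borrowed from the theory
of finitely correlated states \cite{FNW}, where the auxiliary space is
finite-dimensional.

\subsection{The Hamiltonian}
Give the chain the nearest neighbor interaction $h=-(q+q^{-1})e$, and write
$\delta B=\sum_k[h_{k,k+1},B]$ for local $B$. For $n=2$, up to constant and
telescoping terms, $\sum_k h_{k,k+1}$ is the antiferromagnetic XXZ Hamiltonian
\[
\frac12\sum_k\big(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}
+\Delta\,\sigma^z_k\sigma^z_{k+1}\big),\qquad\Delta=\cosh\lambda>1 .
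\]

The function $-\log|b_{s,\vartheta}|$ is a Green function of the annulus
$1<|z|<q^{-n}$. Therefore
\begin{equation}\label{eps}
\epsilon_s(\vartheta):=-2\sinh\lambda\;z\partial_z\log b_{s,\vartheta}
\big|_{z=1}
=2\sinh\lambda\sum_{m\in\mathbb Z}
\frac{\sinh((n-s)m\lambda)}{\sinh(nm\lambda)}\,e^{\ii m\vartheta}
\end{equation}
is a positive multiple of the Poisson kernel for the boundary point $z=1$,
evaluated at $q^{-s}e^{\ii\vartheta}$. The term $m=0$ of the sum is $1-s/n$.
Let $H\ge0$ be the self-adjoint operator on $\cF$ given by the function
$\sum_l\epsilon_{s_l}(\vartheta_l)$ of the zeros.

\begin{prop}\label{ham}
The group $e^{\ii tH}$ implements the dynamics generated by $\ii\delta$. The
$\omega_i$ are distinct pure ground states, and $H|_{\cF_{ii}}$ is the
Hamiltonian in the GNS representation of $\omega_i$.
\end{prop}
\pf
Put $\zeta=\exp(-2\ii t\sinh\lambda/n)$ and $W(t)=\cT^{-1}\cT(\zeta)$. By
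(\ref{eps}), $W(t)=1+\ii tH+O(t^2)$, uniformly on each $\cB_M$. The main step
is the norm estimate
\begin{equation}\label{ad}
W(t)\pi(B)W(t)^{-1}=\pi(B+\ii t\,\delta B)+O(t^2)\qquad(B\text{ local}).
\end{equation}

Since $\cT$ commutes with $W(t)$, it may be assumed that $B$ is supported in
$[3,N]$. The operator $\cT(\zeta)$ is left multiplication by $\Phi(\zeta)$,
followed by the unitary
\[
V\otimes\cF\to\cF,\qquad v_a\otimes f\mapsto f\,\Theta^a(\zeta)^\dagger ,
\]
which commutes with left multiplications on $\cF$. Proposition~\ref{exchange}
gives
\[
\Phi(\zeta,1,\ldots,1)=\mathcal R\,\Phi(1,\ldots,1,\zeta),\qquad
\mathcal R=R_{12}(\zeta)R_{23}(\zeta)\cdots R_{N,N+1}(\zeta).
\]
So $\Phi(\zeta)\pi(B)\Phi(\zeta)^\dagger$ is $\mathcal RB\mathcal R^{-1}$,
where the first factor is the copy of $V$ that was split off, and factor $k+1$
is site $k$. Differentiating $R$ gives
\[
R(\zeta)=1+\ii th+t\big(c_1+c_2(G_2-G_1)\big)+O(t^2)
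\]
with constants $c_1,c_2$. The terms containing $G$ add up to a multiple of
$G_{N+1}-G_1$, which commutes with $B$. Hence
$\mathcal RB\mathcal R^{-1}=B+\ii t\,\delta B+O(t^2)$, and the displayed terms
do not act on the first factor. This proves (\ref{ad}).

Vectors $f$ with boundedly many zeros form a core for $H$. For such $f$,
(\ref{ad}) shows that $W(t)\pi(B)f$ is differentiable at $t=0$. Since
$(W(t)-1)/t\to\ii H$ pointwise on $\cB$, the vector $\pi(B)f$ lies in the
domain of $H$, and $[H,\pi(B)]f=\pi(\delta B)f$. Local observables form a core
for the generator of the dynamics \cite[Theorem 6.2.4]{BR}. So
$e^{\ii tH}$ implements it.

By Theorem~\ref{realize}(a), $\Omega_i$ is cyclic in $\cF_{ii}$ and the
$\omega_i$ are distinct. As $H\ge0$ and $H\Omega_i=0$, they are ground states.
The commutant of a ground state representation commutes with its Hamiltonian
\cite[Proposition 5.3.19]{BR}. By Proposition~\ref{vacuum} the kernel of $H$
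in $\cF_{ii}$ is one-dimensional, so $\omega_i$ is pure.
\done

\section{Excitations}
\subsection{Vertex operators of type II}
Proposition~\ref{blaschke} restricts the zeros, but does not show that any
occur. They are produced by the vertex operators of type II
(\cite{DJO}, \cite[Theorem 3.4]{K}). In adjoint form, these are homomorphisms
\[
\Xi:L_i\otimes V^\vee(z)\to L_{i-1},\qquad
x\otimes\bar u_{i-k}\mapsto\Xi_kx,
\]
where $\Xi_k$ raises degree by $k$. Normalize them by
$\Xi_0|i\rangle=\Phi_0|i\rangle$. They satisfy
\begin{align*}
E_j\Xi_k&=q^{-\kappa_j(i-k)}\Xi_kE_j-[j\equiv i-k]\,\Xi_{k-1},\\
F_j\Xi_k&=\Xi_kF_j-[j\equiv i-k-1]\,\Xi_{k+1}K_j^{-1}.
\end{align*}
For $k\ge0$,
\begin{equation}\label{compare}
\Xi_k|i\rangle=q^{-\nu(k)}\Phi_k|i\rangle,\qquad
\langle i-1|\Xi_{-k}=q^{-\nu(k)}\langle i-1|\Phi_{-k}.
\end{equation}
To see this, take $j\equiv i-k$. Then
$E_j\Phi_k|i\rangle=-q^{1+[k\equiv0]}\Phi_{k-1}|i\rangle$ and
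$E_j\Xi_k|i\rangle=-\Xi_{k-1}|i\rangle$, while the other $E$'s kill both
vectors. A vector of positive degree is determined by its images under the
$E$'s, so the first identity follows by induction. The second follows in the
same way from $F_j$ with $j\equiv i+k-1$.

Fix a free ultrafilter on the positive integers, and let $\cF^\omega$ be the
corresponding ultrapower of $\cF$. Its elements are bounded sequences
$(f_k)_k$, modulo those tending to zero along the ultrafilter. Bounded
operators act on it term by term. Let $\xi$ be the coordinate on the unit
circle. For $f\in\cF^0$ set
\[
J(f\otimes\xi^{-m})=C^{-1/2}(\Xi_{nk+m}f)_k .
\]

\begin{prop}\label{create}
$J$ extends to an isometry $\cF\otimes L^2(S^1)\to\cF^\omega$. It intertwines
the coefficient of $\zeta^r$ in $\cT(\zeta)\otimes b_{n-1,0}(\zeta/\xi)$ with
$\cT_r$. Consequently $\Sigma$ is stable under multiplication by
$b_{n-1,0}(\zeta/\xi)$, for every $|\xi|=1$.
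\end{prop}
\pf
For each $k$, $\langle\Xi_{nk+m'}x',\Xi_{nk+m}x\rangle$ is a contravariant
form on $L_i\otimes V^\vee(z)$. For $x=x'=|i\rangle$ it tends to
$C\delta_{mm'}$, by (\ref{asym}) and (\ref{compare}). By the Lemma it tends to
$C\delta_{mm'}\langle x',x\rangle$ in general. So $J$ is an isometry, and
$\sup_k\|\Xi_kx\|<\infty$.

Put $\Xi(\xi)=\sum_k\xi^k\Xi_k$ and $\phi(y)=\psi(q^{-n-1}y)$. As formal
series,
\[
\phi(\xi^n/\zeta^n)^{-1}\,\Phi(\zeta)\Xi(\xi)
=-\frac\xi\zeta\,\phi(\zeta^n/\xi^n)^{-1}\,\Xi(\xi)\Phi(\zeta).
\]
Indeed, by (\ref{F1}) and (\ref{compare}), both sides have the matrix element
$g^{-1}(v_{i-1}-\xi\zeta^{-1}v_i)$ between highest weight vectors. The
coefficients of each side define a contravariant form between
$V(z)\otimes L_{i-2}$ and $L_i\otimes V^\vee(z)$, so the Lemma applies.

Write $1/\phi(y)=\sum_{l\ge0}\alpha_ly^l$. The coefficient of $\zeta^r\xi^k$
in the last identity is
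\[
\sum_l\alpha_l\,\Phi_{r+nl}\Xi_{k-nl}\,x
=-\sum_l\alpha_l\,\Xi_{k-1+nl}\Phi_{r+1-nl}\,x .
\]
The number of terms on the right is bounded independently of $k$. The left
side converges uniformly in $k$, since $\|\Phi_r\|\le1$ and
$\sum|\alpha_l|<\infty$. So the identity passes to the ultrapower. The
coefficients of $\phi$ are also absolutely summable, so the convolution on the
left can be inverted. The result is
\[
\Phi_rJ(f\otimes\xi^{-m})=\sum_l\hat b_l\,J(\Phi_{r-l}f\otimes\xi^{-m-l}),
\qquad
\sum_l\hat b_l\eta^l=-\eta^{-1}\frac{\phi(\eta^{-n})}{\phi(\eta^n)}
=b_{n-1,0}(\eta).
\]
Insert this in (\ref{Tr}), which converges uniformly because
$\sum_lq^{-l}\|\Phi_lx'\|<\infty$. This proves the intertwining relation.

The $C^*$-algebra generated by the $\cT_r$ acts on $\cF^\omega$ and preserves
the range of $J$. Its spectrum therefore contains the joint spectrum on that
range, which gives the last claim.
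\done

\subsection{The gap}
\begin{thm}\label{gap}
Let $n\ge2$ and $0<q<1$. In the GNS representation of each $\omega_i$, zero is
a simple eigenvalue of the Hamiltonian, and the least point of the rest of the
spectrum is
\[
\gamma=\epsilon_1(\pi)+\epsilon_{n-1}(\pi)
=2\sinh\lambda\sum_{m\in\mathbb Z}(-1)^m\,
\frac{\cosh((n-2)m\lambda/2)}{\cosh(nm\lambda/2)}>0 .
\]
\end{thm}
\pf
For fixed $s$, the even function $\epsilon_s$ decreases on $[0,\pi]$. This
follows by comparing the Poisson kernel with its reflection in a line through
the origin, and applying the maximum principle in the half annulus containing
$z=1$. Put $\mu(s)=\epsilon_s(\pi)=\min\epsilon_s$. Since
$\epsilon_s(\vartheta)$ is harmonic in $(\lambda s,\vartheta)$, the function
$\mu$ is concave on $(0,n)$. It tends to zero at both ends, so its
$n$-periodic extension is subadditive.

On $\cF_{ii}$, $\sum s_l\equiv0$. If there is at least one zero, then
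\[
\sum_l\epsilon_{s_l}(\vartheta_l)\ \ge\ \sum_l\mu(s_l)\ \ge\
\mu(s_1)+\mu(n-s_1)\ \ge\ \mu(1)+\mu(n-1).
\]
The last step uses concavity and $1\le s_1\le n-1$.

By (\ref{reflect}), $\Sigma$ has a symmetry replacing each zero
$(s,\vartheta)$ by $(n-s,\vartheta)$. Start from a constant, add the zero
$(n-1,\pi)$ by Proposition~\ref{create}, apply this symmetry, and add
$(n-1,\pi)$ again. The result is a point of $\Sigma$ with $\sum s_l=n$ and
energy $\gamma$. The energy is continuous on $\cB$, and the operators
$H|_{\cF_{ii}}$ are unitarily equivalent. So $\gamma$ belongs to the spectrum
of each.
\done

\subsection{The case of $U_q(\widehat{\mathfrak{sl}}_2)$}
Let $n=2$. Every zero now has $s=1$, so it lies at $z=q^{-1}w$ with
$w=e^{\ii\vartheta}$. Its energy is
\[
\epsilon(\vartheta)=\sinh\lambda\sum_{m\in\mathbb Z}
\frac{e^{\ii m\vartheta}}{\cosh m\lambda},\qquad\text{and}\qquad
\gamma=2\epsilon(\pi)=2\sinh\lambda\prod_{m\ge1}\tanh^2(m\lambda/2).
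\]

Let $V_w$ be the quotient of $V^\vee(z)$ by $\bar u_{m-2}=w^{-1}\bar u_m$. It
is a two-dimensional unitary evaluation module. The correspondence
$\xi^{-m}\leftrightarrow\bar u_{i-m}$ identifies $L^2(S^1)$ with
$\int^\oplus V_w$, where $w=\xi^2$.

The algebra $U$ acts on $\cF^0$ as follows. Write
$|x\rangle\langle x'|=\bar x'\otimes x\in\bar L_j\otimes L_i$, and give the
conjugate of a module the action
\[
E_m\bar x=-\overline{F_mx},\qquad F_m\bar x=-\overline{E_mx},\qquad
K_m\bar x=\overline{K_m^{-1}x}.
\]
Conjugation preserves unitarity, reverses tensor products, and turns
$V^\vee(z)$ into $V(z)$. Each $\cT_r$ is the composition of $\Phi$, a power of
$z$, and the conjugate of (\ref{dual}). So it commutes with $U$, the action on
series being taken term by term.

\begin{thm}\label{fock}
For every $\Delta>1$ there are unitary isomorphisms
\[
\cF_{ij}\ \cong\ \bigoplus_{M\ge0,\ M\equiv i-j}\
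\int^\oplus_{0<\vartheta_1<\cdots<\vartheta_M<2\pi}
V_{w_1}\otimes\cdots\otimes V_{w_M}\;d\vartheta_1\cdots d\vartheta_M,
\qquad w_l=e^{\ii\vartheta_l}.
\]
They are $U$-equivariant on $\cF^0$, and they turn $H$ into multiplication by
$\sum_l\epsilon(\vartheta_l)$. In particular, the spectrum of $H$ on
$\cF_{ij}$ is $\bigcup_{M\equiv i-j}[M\epsilon(\pi),M\epsilon(0)]$, and it is
absolutely continuous apart from the vectors $\Omega_i$.
\end{thm}
\pf
The $M$-th summand will be the spectral subspace of $\cB_M$. The proof is by
induction on $M$, for all $i,j$ together. The case $M=0$ is
Proposition~\ref{vacuum}, since
$\bar x'\otimes x\mapsto\langle x',q^Dx\rangle$ is an invariant functional.
For the inductive step, let $c\in\{0,1\}$ with $c\equiv i-j$, and put
$Q_k=q^{-3k}\cT_{2k+c}$. The behavior of $Q_k$ for large $k$ will be computed
in two ways.

\smallskip
{\em First computation.} For $x\in L_i$ there are vectors
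$y_l(x)\in L_i\otimes V^\vee(z)$ such that
\[
q^{-3k}\Phi_{2k+l}\,x=\Xi\big(w^{-k}y_l(x)\big),\qquad
y_{l+2}(x)=q^3w^{-1}y_l(x)\qquad(k,l\in\mathbb Z).
\]
For $x=|i\rangle$ this is (\ref{compare}). It passes from $x$ to $F_mx$ by
(\ref{int}), since $\Xi$ is a homomorphism. The $y_l(x)$ are unique because
$J$ is injective. For $f=|x\rangle\langle x'|\in\cF^0\cap\cF_{ij}$ set
\[
Af=C^{1/2}\sum_lq^{-l}\,\overline{\Phi_lx'}\otimes y_{l+c}(x)\ \in\
\cF_{i,j-1}\otimes L^2(S^1).
\]
The index $l$ is bounded below. The $l$-th term has norm $O(q^{2l})$ and
involves only powers $\xi^{-m}$ with $m-l$ bounded. So $Af$ is an analytic
function of $\xi$ on the circle. By (\ref{Tr}), $\sup_k\|Q_kf\|<\infty$ and
\begin{equation}\label{ann}
(Q_{k+m}f)_k=J(w^{-m}Af)\qquad(m\in\mathbb Z).
\end{equation}
The map $A$ commutes with $U$. Indeed, $Q_k$ and $\Xi$ do, so each component
of $XAf-AXf$ of fixed degree in $\bar L_{j-1}$ is killed by $J$.

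\smallskip
{\em Second computation.} Let $\bw=\{w_1,\ldots,w_M\}$ denote the zeros. The
nearest poles of $\tau$ outside the annulus are at $z=q^{-3}w_l$, with the
same multiplicities as the zeros. If some zero is multiple, the mean square
over $1\le k\le K$ of the function representing $Q_k$ tends to infinity with
$K$. By Fatou's lemma and the bound on $\|Q_kf\|$, such $\tau$ form a null
set. For simple zeros, the residue theorem gives
\begin{equation}\label{res}
Q_k=\cT\cdot\Big(\sum_l\rho_l(\bw)\,w_l^{-k}+o(1)\Big),
\end{equation}
locally uniformly in $\bw$, where the $\rho_l$ are continuous and nowhere
zero.

\smallskip
{\em Removing one zero.} Choose disjoint closed arcs $I_1,\ldots,I_M$. Let $O$
be the set of $\bw$ with $w_l$ in the interior of $I_l$ for each $l$, and let
$\chi\in C_c(O)$. Apply $\chi(\bw)$ to (\ref{ann}). By
Proposition~\ref{create} it passes through $J$ and becomes
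$\chi(\bw'\cup\{w\})$, where $\bw'$ denotes the zeros in the factor
$\cF_{i,j-1}$.

Now combine the values of $m$ so as to approximate uniformly a continuous
function of $w$ equal to $1$ on $I_M$ and $0$ on the other arcs. By
(\ref{res}),
\[
\big(\cT\rho_M\,w_M^{-k}\,\chi(\bw)f\big)_k
=J\big(1_{I_M}(w)\,\chi(\bw'\cup\{w\})\,Af\big).
\]
The same holds for finite sums of such terms. Take norms, and apply the
inductive hypothesis to the part of $\cF_{i,j-1}$ with $M-1$ zeros. It follows
that
\[
\hat f(\bw)=\rho_M(\bw)^{-1}\,(Af)(\bw',w_M),\qquad
\bw'=\{w_1,\ldots,w_{M-1}\},
\]
defines an isometry from the spectral subspace of $O$ in $\cF_{ij}$ into
$\int_O^\oplus V_{w_1}\otimes\cdots\otimes V_{w_M}$, commuting with functions
of $\bw$. Here the first $M-1$ factors are taken in the order of the inductive
hypothesis. In particular, the spectral measure is absolutely continuous.

\smallskip
{\em Surjectivity.} The fibre of the range at $\bw$ is spanned by the values
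$\hat f(\bw)$, with $f$ in a countable basis of $\cF^0\cap\cF_{ij}$. The
algebra $U$ acts by bounded operators on the direct integrals, and $A$ is
equivariant. So $f\mapsto\hat f(\bw)$ is equivariant for almost every $\bw$.
A tensor product of two-dimensional evaluation modules is irreducible unless
two of the parameters have ratio $q^2$ \cite{CP}. Here they all have the same
modulus, so each fibre of the range is either zero or the whole tensor
product.

Let $Y\subset(S^1)^M$ be the symmetric set on which the spectral multiplicity
is nonzero. Up to a null set, it consists of the points $(\bw',w)$ at which
some $Af$ is nonzero. The Fourier coefficients of $Af$ decay exponentially, so
$(Af)(\bw',w)$ is analytic in $w$ for almost every $\bw'$. Hence $1_Y$ is
almost everywhere independent of its last variable. By symmetry it is almost
everywhere constant. The constant is $1$, because $\Sigma$ meets the open set
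$\cB_M$ by Proposition~\ref{create}, and the two spaces $\cF_{ij}$ with
$i-j\equiv M$ are exchanged by $\cT$.

Finally, split the simplex $0<\vartheta_1<\cdots<\vartheta_M<2\pi$ into
countably many measurable pieces, each contained in some $O$. This completes
the induction. The assertions about the spectrum follow because $\epsilon$ is
analytic and nonconstant.
\done

\noindent{\bf Remarks}

\smallskip\noindent
1. Theorem~\ref{fock} is the description of the space of states conjectured in
\cite{DFJMN} and developed in \cite{JM}. The dispersion relations (\ref{eps})
for integer $s$ were predicted by the Bethe ansatz \cite{CG,BVV} and by vertex
operators \cite{DFJMN,DO}. Determining an eigenvalue from its zeros and its
functional equations is the idea behind the inversion method \cite{B,KZ},
where the analytic properties are assumed. Here they are proved. The
identification of the vertex operator states with states of the lattice model
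is described as unproved in \cite[\S1.5.3]{DA}.

\smallskip\noindent
2. For $n=2$, Matsui \cite{M} classified the ground states for large $\Delta$.
Aizenman, Duminil-Copin and Warzel \cite{ADW} constructed two N\'eel ordered
ground states for all $\Delta>1$. See \cite{R} for a recent account. These
works do not determine the value of the gap or the excitation spectrum.

\smallskip\noindent
3. By Theorem~\ref{realize}(c) and Proposition~\ref{ham}, the traces computed
in \cite{JMMN,K} are expectation values in pure ground states. For example,
let $n=2$ and $K_1=q^{\mathsf h}$. Then $\omega_0(\sigma^z_1)$ is the mean of
$\mathsf h$ on $\cH_0$ minus its mean on $\cH_1$, both taken with weight
$q^{2D}$. The level 1 characters and Jacobi's identities give Baxter's
formula
\[
\omega_0(\sigma_1^z)=\frac{\sum_m(4m-1)q^{4m^2-2m}}{\sum_mq^{4m^2-2m}}
=-\prod_{m\ge1}\tanh^2(m\lambda).
\]
D'Alimonte \cite{DA} recently proved the corresponding formula for the
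classical six-vertex model by a probabilistic argument.

\smallskip\noindent
4. Two questions are left open. First, it is not shown that every ground state
is a mixture of the $\omega_i$. For $n=2$ and large $\Delta$ this follows from
\cite{M}. The gap in Theorem~\ref{gap} is that of the infinite chain in the
states $\omega_i$, and no claim is made about finite chains. Second, for $n>2$
the analog of Theorem~\ref{fock} is not proved. It would require showing that
the $s_l$ are integers, and constructing the particles with $1<s<n-1$.

\end{document}
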